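\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\disc}{disc}

\title{The Koml\'os Bound for All Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Koml\'os bound for rounding needs only small determinants, and not short vectors. If every projection of a lattice has determinant at most one, then every point of its span is within $\ell_\infty$-distance $4.27$ of the lattice. This determines the $\ell_\infty$ covering radius of every stable lattice up to a constant. The result follows from a covering criterion for general symmetric convex bodies, proved by a polynomial method. The same criterion gives $\pm1$ colorings of constant discrepancy that also satisfy prescribed congruences.
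\end{abstract}

\section{Introduction}
The discrepancy of a matrix $A\in\R^{m\times n}$ is $\disc(A)=\min_{x\in\{-1,1\}^n}\|Ax\|_\infty$. It is twice the least error made in rounding the all-$\frac12$ vector to a $0/1$ vector. The corresponding quantity for a lattice $\Lambda\subset\R^m$, of any positive rank, is its covering radius
\[
\mu_\infty(\Lambda)=\max_{y\in\spn\Lambda}\ \min_{z\in\Lambda}\|y-z\|_\infty .
\]
In both settings, one would like to know which Euclidean information forces the error to be bounded independently of the dimension.

\paragraph{The Koml\'os problem.}
Koml\'os conjectured that $\disc(A)=O(1)$ when the columns of $A$ have length at most $1$. Partial coloring \cite{Spe} gives $O(\log n)$, and Banaszczyk's Gaussian method \cite{Ban} gives $O(\sqrt{\log n})$. Bansal, Laddha and Vempala \cite{BLV} asked for a principle behind both methods, and recovered their main consequences by a single process. After an improvement by Bansal and Jiang \cite{BJ}, the conjecture was proved by Guo, Fang and Lu \cite{GFL}. Simpler proofs and efficient algorithms followed \cite{KarL,GFL2,AS}. The proof in \cite{GFL} uses a probability density on the cube that changes little under short translations. This property is preserved, with no loss, as the columns are eliminated one at a time.

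\paragraph{Determinant bounds.}
The basic obstructions to rounding are determinants and volumes \cite{LSV,KL,DNTT}. For a lattice with dual $\Lambda^*$, the relevant parameter is
\[
\delta(\Lambda)=\max_{\{0\}\ne\Gamma\subseteq\Lambda^*}\det(\Gamma)^{-1/\rank\Gamma},
\]
where $\Gamma$ ranges over sublattices. Equivalently, $\delta(\Lambda)$ is the largest value of $\det(\Lambda')^{1/\rank\Lambda'}$ over the nonzero lattices $\Lambda'$ obtained by projecting $\Lambda$ orthogonally onto a subspace of its span. If $\Lambda$ is generated by vectors of length at most $1$, then $\delta(\Lambda)\le1$ by Hadamard's inequality.

Many other lattices satisfy this bound. A lattice is \emph{stable} if it has determinant $1$ and no sublattice has smaller determinant. The dual of a stable lattice is stable, so these lattices have $\delta=1$. They are the building blocks of the subject, since every lattice has a canonical filtration whose quotients are scaled stable lattices (see \cite{RS,RR}). A stable lattice of rank $n$ need not have any nonzero vector shorter than $\Omega(\sqrt n)$.

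\paragraph{Limitations of the known methods.}
The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}, together with Gaussian tail bounds, gives $\mu_\infty(\Lambda)=O(\log^{3/2}(2m))\,\delta(\Lambda)$. Reis and Rothvoss \cite{RR} developed this approach for general convex bodies, and Letwin, Reis and Rothvoss \cite{LRR} recently sharpened the covering estimates for this class of lattices. Any estimate in terms of the Gaussian size of the cube loses a factor of order $\sqrt{\log m}$, just as Banaszczyk's bound does. The method of \cite{GFL} avoids that loss, but each of its steps eliminates a short lattice vector, and here there may be none. To our knowledge, no dimension-free bound in terms of $\delta$ was known.

\subsection{Our results}
We show that the determinant condition alone gives the Koml\'os bound.

\begin{thm}[Koml\'os bound for lattices]\label{thm:cube}
Every lattice $\Lambda\subset\R^m$ satisfies
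\[
\mu_\infty(\Lambda)\le\frac{e\pi}{2}\,\delta(\Lambda)<4.27\,\delta(\Lambda).
\]
Conversely, $\mu_\infty(O\Lambda)\ge\delta(\Lambda)/2$ for some orthogonal matrix $O$.
\end{thm}

Thus, up to a constant, $\delta$ is the best possible rotation-invariant upper bound on $\mu_\infty$. For every stable lattice of full rank we get $1/2\le\mu_\infty(\Lambda)<4.27$, the lower bound being by volume.

Theorem \ref{thm:cube} is a case of a criterion for general bodies. By a \emph{density on} a symmetric convex body $K\subset\R^m$ we mean an even $C^1$ probability density $\rho$ on $\R^m$ that vanishes outside $K$. Its variation in direction $u$ is the seminorm $\var_\rho(u)=\int|\partial_u\rho|$. A \emph{lattice projection} is a linear map $\pi:\spn\Lambda\to\R^k$ with $k\geq1$ and $\pi(\Lambda)=\Z^k$.

\begin{thm}[Covering criterion]\label{thm:main}
Let $\Lambda\subset\R^m$ be a lattice and $\rho$ a density on a symmetric convex body $K$. Suppose that for every lattice projection $\pi$ onto $\R^k$ there are $u_1,\dots,u_k\in\spn\Lambda$ with
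\begin{equation}\label{eq:crit}
|\det(\pi u_1,\dots,\pi u_k)|\ge1\qquad\text{and}\qquad\frac1k\sum_{i=1}^k\var_\rho(u_i)\le\frac2e .
\end{equation}
Then $\spn\Lambda\subseteq\Lambda+K$.
\end{thm}

The directions $u_i$ need not be lattice vectors, and they are chosen separately for each projection. With orthogonal directions, we obtain the analogue for all lattices of the criterion in \cite{GFL}.

\begin{cor}\label{cor:euclid}
If $K$ has a density with $\var_\rho(u)\le\kappa\|u\|_2$ for all $u$, then every lattice satisfies $\spn\Lambda\subseteq\Lambda+\frac e2\kappa\,\delta(\Lambda)K$.
\end{cor}

\subsubsection{Flexibility of the method}

\paragraph{Several bounds at once.}
Taking products of densities shows that one lattice point can meet both the Koml\'os bound and a bound of Banaszczyk's type.

\begin{thm}\label{thm:both}
Let $K\subset\R^m$ be a symmetric convex body of standard Gaussian measure at least $1/2$. Then every lattice satisfies $\spn\Lambda\subseteq\Lambda+7\delta(\Lambda)\,(K\cap[-1,1]^m)$.
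\end{thm}

\paragraph{Colorings with congruences.}
Because $e<3$, Theorem \ref{thm:main} can confine an integer variable to the interval $(-1,2)$, and so it also produces colorings. Let $G$ be a finite abelian group and $g_1,\dots,g_n\in G$. For a character $\chi:G\to\R/\Z$, put
\[
q_A(\chi)=\min\big\{\theta^\top(I+A^\top A)^{-1}\theta\ :\ \theta\in\R^n,\ \theta_j\equiv\chi(g_j)\ (\mathrm{mod}\ 1)\text{ for all }j\big\}.
\]

\begin{thm}[Koml\'os with congruences]\label{thm:signs}
There is an absolute constant $c>0$ with the following property. Suppose that the columns of $A\in\R^{m\times n}$ have length at most $1$ and that $\sum_{\chi\ne0}e^{-c\,q_A(\chi)}\le1/100$. Then for every $g\in G$ there is $x\in\{-1,1\}^n$ with
\[
\|Ax\|_\infty\le200\qquad\text{and}\qquad\sum_{j:\,x_j=1}g_j=g .
\]
\end{thm}

The trivial group gives the theorem of \cite{GFL}, with a worse constant. In general the hypothesis is a character sum bound, of the kind used in the Fourier approach to discrepancy \cite{HR}. All our results are existence statements, and we do not obtain efficient algorithms.

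\paragraph{Origins of the method.}
The use of directional variation, and the idea of preserving it by a monotone rearrangement, come from \cite{SV,GFL,KarL}. We rearrange spaces of polynomials instead of sets. The induction is a form of the Kawamata--Shokurov method of tie-breaking and lifting \cite{KM}. It is closest to work on Fujita's freeness conjecture, in which a center of singularities is forced to be a point \cite{AnS,Han,OAI}. Averaging over a basis is due to Fujita and Odaka \cite{FO}, and restricting such averages to a divisor follows Abban and Zhuang \cite{AZ}. Counting dimensions through valuations and the Brunn--Minkowski inequality is standard for Newton--Okounkov bodies \cite{KK}. The point of our proof is that small variation survives all these operations without loss.

\section{The Framework}\label{sec:framework}
We identify $a\in\Z^n$ with the monomial $z^a$ in the ring $R=\C[z_1^{\pm1},\dots,z_n^{\pm1}]$. For finite $S\subset\Z^n$, let $R_S$ be the span of $\{z^a:a\in S\}$. A body contains an integer point exactly when some nonzero polynomial has all its exponents in the body. We construct such a polynomial by the following process, whose terms are defined in Section \ref{sec:general}.

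\medskip
\begin{algorithm}[H]
\caption{RestrictAndLift}
Start on the torus $(\C^*)^n$ with the empty system.

\While{some coordinate $z_i$ is not constant on the current variety}{
Add mass to the system until the slack of some divisor reaches zero.

Break ties, so that a single such divisor $E$ is selected.

Restrict the system to $E$, and make $E$ the current variety.
}
Lift a differential form from the last variety back to the torus.
\end{algorithm}

\subsection{Example: the first step}
This subsection is an informal overview. Suppose that $N$ is large and that $g$ has its exponents in $NK$. We think of $g^{1/N}$ as a fractional polynomial with exponents in $K$. If it vanishes to order $n$ at a point, and to suitably low order along the subvarieties through that point, then a vanishing theorem produces a true polynomial with exponents in a slight enlargement of $K$.

High order at a point comes from counting. If $K$ has volume $r^n$, the available space has dimension about $(Nr)^n$. So it has a basis whose average order at the point is at least about $Nrn/e$, and $r>e$ is enough. This plays the role of the pigeonhole step in partial coloring.

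The difficulty is that the basis may vanish too much along a subvariety, say of dimension $k$. We then pass to that subvariety and count again. Its functions are controlled by a lattice projection onto $\R^k$, which explains the form of \eqref{eq:crit}. If each round used a new copy of $K$, the costs would add up, as they do in partial coloring. Instead, we reuse the old space. Sorting it by order of vanishing along the subvariety splits it into pieces. If the space grew little when multiplied by a set of monomials, the same is true of the pieces on average. By isoperimetry the typical piece is then large, and all the mass spent so far counts again in the next round.

\subsection{The General Framework}\label{sec:general}

\paragraph{Fields and divisors.}
An \emph{$R$-field} is a finitely generated field $F\supseteq\C$ with a $\C$-algebra homomorphism $\phi:R\to F$. Its \emph{dimension} is the transcendence degree of $F$, and its \emph{rank} is that of $\phi(R)$. A \emph{model} is a smooth projective variety with function field $F$. Unless stated otherwise, a \emph{valuation} is the order of vanishing $v=v_E$ along a prime divisor $E$ on some model. It is \emph{interior} if $v(\phi(z_i))=0$ for all $i$.

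A \emph{divisor of $F$} is a $\Q$-divisor $N$ on a model, identified with its pullbacks to higher models. It has a coefficient $v(N)$ at every valuation, and $N\le N'$ means that $v(N)\le v(N')$ for all $v$. Being nef or big does not depend on the model. A nonzero finite-dimensional $\C$-subspace $W\subset F$ defines a divisor $[W]$ by
\[
v([W])=-\min_{0\ne f\in W}v(f).
\]
It is base-point free on a suitable model, and hence nef.

\paragraph{Slack.}
A \emph{form} is a nonzero rational differential form of top degree. For a form $\omega$, let $v_E(\omega)$ be its order along $E$ on a model containing $E$. Define
\begin{equation}\label{eq:slack}
s(v;\omega,N)=1+v(\omega)+v(N).
\end{equation}
This is affine in $N$. If $N$ is defined on $Y$, it is the log discrepancy of $v$ for the pair $(Y,-\dv\omega-N)$. We use four standard facts.
\begin{itemize}
\item[(F1)] \emph{Resolution.} Given finitely many divisors, forms, valuations and rational functions, there is a model on which the divisors are defined, the valuations are prime divisors, and the functions are morphisms to $\mathbb P^1$. All the associated divisors can be taken to be supported on one simple normal crossing (snc) divisor.
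\item[(F2)] If a $\Q$-divisor on a smooth variety has snc support and coefficients $<1$ (respectively $\le1$), then all its log discrepancies are $>0$ (respectively $\ge0$) \cite[Cor.~2.31]{KM}.
\item[(F3)] \emph{Kodaira's lemma.} If $H$ is nef and big, the model and snc divisor in (F1) can be chosen so that $H-Z$ is ample for an effective $\Q$-divisor $Z$ supported on the snc divisor \cite[Prop.~2.61]{KM}.
\item[(F4)] \emph{Kawamata--Viehweg vanishing.} If $N$ is nef and big with snc support on $Y$, then $H^1(Y,K_Y+\lceil N\rceil)=0$ \cite[Thm.~9.1.18]{Laz}.
\end{itemize}
When the $\phi(z_i)$ are morphisms $Y\to\mathbb P^1$, let $Y^\circ$ be the open set on which all of them are finite and nonzero. A valuation is interior exactly when its center meets $Y^\circ$.

Call $N$ \emph{solvable} if some form $\eta$ has $s(v;\eta,N)>0$ for all valuations $v$, interior or not. If $N$ has snc support on $Y$, then by (F2) this is equivalent to $H^0(Y,K_Y+\lceil N\rceil)\ne0$. In dimension zero there are no valuations, and we regard the zero divisor as ample and solvable.

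\paragraph{Systems.}
A \emph{system} $\cW$ on $F$ is a finite, possibly empty, list of nonzero finite-dimensional subspaces $W_j\subset F$ with positive rational weights $c_j$. Systems are added by joining the lists and scaled by scaling the weights. The mass of $\cW$, its divisor, and its growth under a nonempty finite set $B\subset\Z^n$ are
\[
|\cW|=\sum_jc_j\dim W_j,\qquad[\cW]=\sum_jc_j(\dim W_j)[W_j],\qquad
\partial_B\cW=\sum_jc_j\dim\big(W_j\,\phi(R_B)\big)-|\cW| .
\]
Here a product of subspaces is the span of the products. Choosing a basis of each $W_j$ gives a \emph{basis divisor}
\[
D=\sum_jc_j\sum_{f\text{ in the basis of }W_j}\dv f .
\]
Every basis divisor is numerically trivial and satisfies $-D\le[\cW]$.

\paragraph{Restriction.}
Let $v_E$ be interior. Then $\C(E)$ is an $R$-field whose dimension is one less than that of $F$. Fix $\varpi\in F$ with $v_E(\varpi)=1$. On a sufficiently high model containing $E$ as a smooth divisor, define
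\[
N_E=\big(N-v_E(N)\dv\varpi\big)\big|_E,\qquad\omega_E=\operatorname{Res}_E\big(\varpi^{-1-v_E(\omega)}\omega\big).
\]
The map $N\mapsto N_E$ is linear and does not depend on the model. If $N$ is ample on such a model, then $N_E$ is ample. For a subspace $W$ and $i\in\Z$, put
\[
W^{\ge i}=\{f\in W:v_E(f)\ge i\},\qquad W^{i}=(\varpi^{-i}W^{\ge i})|_E\subset\C(E).
\]
The system $\cW_E$ consists of the nonzero spaces $W_j^i$, each with weight $c_j$.

\subsection{The Process and its Analysis}
We first prove a discrete form of Theorem \ref{thm:main}. Fix finitely many nonempty finite sets $S_j\subset\Z^n$ and positive rationals $c_j$ with $\sum_jc_j|S_j|=1$. Write
\[
P=\sum_jc_j|S_j|\conv(S_j),\qquad\theta(B)=\sum_jc_j|S_j+B|-1,\qquad B^+=B+\{0,1\}^n .
\]

\begin{thm}\label{thm:discrete}
Let $M>0$. Suppose that for every surjective homomorphism $\pi:\Z^n\to\Z^k$ with $k\ge1$ there is a nonempty finite $B\subset\Z^n$ with
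\begin{equation}\label{eq:disc}
k\,|\pi(B)|^{1/k}\ge e\,(M+\tfrac12)\,\theta(B^+).
\end{equation}
Then $P/M+\Z^n=\R^n$.
\end{thm}

We assume \eqref{eq:disc} until this theorem is proved. Call a system \emph{spread} if $\partial_B\cW\le\theta(B)|\cW|$ for all $B$. Sums and multiples of spread systems are spread. On every $R$-field, define the nef divisor
\[
L=\sum_jc_j|S_j|\,[\phi(R_{S_j})].
\]
It represents one copy of $P$. For interior $v_E$ we have $v_E(L)=0$, and $L_E$ is the divisor $L$ of the $R$-field $\C(E)$.

\paragraph{Roadmap of the proof.}
Lemma \ref{lem:supply} supplies a spread system of mass one at cost $L$. Lemma \ref{lem:mass} shows that a spread system with nonnegative slacks has mass at most $1/M$. Lemmas \ref{lem:system} and \ref{lem:slack} show that restriction preserves mass, spreadness and nonnegative slacks, and Lemma \ref{lem:lift} lifts a form back. Lemma \ref{lem:induction} combines these into the induction. Two routine facts about the step size are in the appendix.

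\begin{lem}[Supply]\label{lem:supply}
Every $R$-field has a spread system $\cU$ of subspaces of $\phi(R)$ with $|\cU|=1$ and $[\cU]\le L$.
\end{lem}
\begin{proof}
Define a ring homomorphism $\Psi:R\to F[[x_1,\dots,x_n]]$ by $\Psi(z^a)=\phi(z^a)\exp\langle a,x\rangle$. It is injective, since distinct exponentials are linearly independent over $F$. Order the monomials $x^\alpha$ by degree and then lexicographically. For finite $S$, consider those $f\in R_S$ for which $\Psi(f)$ has no term before $x^\alpha$, and let $U_\alpha(S)$ be the space of their $x^\alpha$-coefficients. Then $\sum_\alpha\dim_\C U_\alpha(S)=|S|$.

The $x^\alpha$-coefficient of $\Psi(z^a)$ is a scalar multiple of $\phi(z^a)$, so $U_\alpha(S)\subseteq\phi(R_S)$. Its constant term is $\phi(z^a)$, so $U_\alpha(S)\phi(R_B)\subseteq U_\alpha(S+B)$. Hence $\sum_\alpha\dim(U_\alpha(S)\phi(R_B))\le|S+B|$. Take for $\cU$ the nonzero spaces $U_\alpha(S_j)$, each with weight $c_j$.
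\end{proof}

The next lemma is where lattice projections enter.

\begin{lem}\label{lem:proj}
If $F$ has rank $k\ge1$, there is a surjective homomorphism $\pi:\Z^n\to\Z^k$ such that $\dim\phi(R_B)\ge|\pi(B)|$ for all finite $B$.
\end{lem}
\begin{proof}
After renumbering, $\phi(z_1),\dots,\phi(z_k)$ are algebraically independent. The field they generate has the lexicographic Krull valuation, with value group $\Z^k$. Extend it to the fraction field of $\phi(R)$. This is a finite extension, so the new value group is torsion-free of rank $k$. The map sending $a$ to the value of $\phi(z^a)$ is therefore a homomorphism $\pi$ whose image is isomorphic to $\Z^k$. Elements with distinct values are linearly independent over $\C$.
\end{proof}

\begin{lem}[Bounded mass]\label{lem:mass}
Let $F$ have rank $k\ge1$ and let $\cW$ be spread. Suppose that, for some form $\omega$ and divisor $H$, we have $s(v;\omega,H-D)\ge0$ for all interior $v$ and all basis divisors $D$ of $\cW$. Then $|\cW|\le1/M$.
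\end{lem}
\begin{proof}
Assume $|\cW|>0$, and write $W_j$ for the spaces of $\cW$ and $\lambda_j$ for their weights. Take $\pi$ from Lemma \ref{lem:proj} and $B$ from \eqref{eq:disc}, and put $b=|\pi(B)|^{1/k}$.

\emph{The valuation.} Again let $\phi(z_1),\dots,\phi(z_k)$ be algebraically independent. Choose a general point $y$ of a model on which $H$ is defined. It avoids the supports of $H$, $\dv\omega$ and all $\dv\phi(z_i)$, and the elements of every $W_j$ are regular at $y$. The functions $u_i=\phi(z_i)-\phi(z_i)(y)$, for $i\le k$, extend to local analytic coordinates $(u,t)$. Each $g\in\phi(R)$ is algebraic over $\C(u)$, so $dg\wedge du_1\wedge\dots\wedge du_k=0$, and near $y$ the function $g$ depends only on $u$.

Let $v$ be the order of vanishing along the component of $\{u=0\}$ through $y$. This component is smooth of codimension $k$ at $y$. So $v$ is an interior valuation with $s(v;\omega,H)=k$. For nonzero $f=\sum_\alpha f_\alpha(t)u^\alpha$, let $\nu(f)\in\Z_{\ge0}^k$ be the first $\alpha$ with $f_\alpha\ne0$, in the graded lexicographic order. Then $\nu(fg)=\nu(f)+\nu(g)$ and $v(f)=\|\nu(f)\|_1$.

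\emph{Isoperimetry.} For a space $W$, let $d_W(\alpha)$ be the dimension of $\{f\in W:\nu(f)\ge\alpha\}/\{f\in W:\nu(f)>\alpha\}$. For $h\ge1$, put $T_{j,h}=\{\alpha:d_{W_j}(\alpha)\ge h\}$. Then $\sum_h|T_{j,h}|=\dim W_j$.

Let $X$ be the set of values of $\nu$ on $\phi(R_B)$. These functions depend only on $u$, so $|X|=\dim\phi(R_B)\ge b^k$. The space $U=\phi(R_{B^+})$ contains $\phi(R_B)\prod_{i\in I}u_i$ for every $I\subseteq[k]$, so its values include $X+\{0,1\}^k$. Multiplication by a nonzero $g\in U$ shows that $d_{WU}(\alpha+\nu(g))\ge d_W(\alpha)$. Summing over the nonempty $T_{j,h}$,
\[
\dim(W_jU)\ge\sum_h\big|T_{j,h}+X+\{0,1\}^k\big|\ge\sum_h\big(|T_{j,h}|^{1/k}+b\big)^k .
\]
The last step is the Brunn--Minkowski inequality for $T_{j,h}+[0,1]^k$ and $X+[0,1]^k$.

Choose $(j,h)$ with probability $\lambda_j|T_{j,h}|/|\cW|$, and let $r=|T_{j,h}|^{1/k}$. Since $\cW$ is spread, $\E(1+b/r)^k\le1+\theta(B^+)$. Hence $kb\,\E[1/r]\le\theta(B^+)$. By Jensen's inequality and \eqref{eq:disc},
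\begin{equation}\label{eq:r}
\E\,r\ge kb/\theta(B^+)\ge e(M+\tfrac12).
\end{equation}

\emph{Average order.} Among subsets of $\R_{\ge0}^k$ of given volume, the integral of $\|x\|_1$ is least for a simplex $\{\|x\|_1\le\text{const}\}$. Apply this to $T+[0,1]^k$, where $T\subset\Z^k_{\ge0}$ has $r^k$ elements. As $k!\ge((k+1)/e)^k$, we get
\[
\frac1{|T|}\sum_{\alpha\in T}\|\alpha\|_1+\frac k2\ge\frac{k}{k+1}(k!)^{1/k}\,r\ge\frac{kr}{e}.
\]
Each $W_j$ has a basis in which exactly $d_{W_j}(\alpha)$ elements have value $\alpha$. By \eqref{eq:r}, the resulting basis divisor satisfies $v(D)\ge|\cW|\,(k\,\E r/e-k/2)\ge kM|\cW|$. On the other hand, $v(D)\le s(v;\omega,H)=k$.
\end{proof}

We turn to restriction. In the next three lemmas, $v_E$ is an interior valuation.

\begin{lem}[Restricting a system]\label{lem:system}
Let $\beta$ be the maximum of $v_E(D)$ over the basis divisors of $\cW$.
\begin{enumerate}
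\item We have $|\cW_E|=|\cW|$ and $\partial_B\cW_E\le\partial_B\cW$ for all $B$.
\item Every basis divisor of $\cW_E$ equals $D_E$ for a basis divisor $D$ of $\cW$ with $v_E(D)=\beta$.
\item There is a nef divisor $Q\le[\cW]$ with $v_E(Q)=-\beta$ and $Q_E=[\cW_E]$.
\end{enumerate}
\end{lem}
\begin{proof}
By linearity it suffices to treat one space $W$ of weight one. Since $W^i\cong W^{\ge i}/W^{\ge i+1}$, we have $\sum_i\dim W^i=\dim W$. Monomials have order zero along $E$, so the product of $W^i$ with the image of $R_B$ lies in $(W\phi(R_B))^i$. Summing dimensions proves the first part.

Bases of the spaces $W^i$ lift to a basis of $W$ having exactly $\dim W^{\ge i}$ elements in each $W^{\ge i}$. No basis has more. This proves the second part, and shows that $\beta=\sum_ii\dim W^i$.

For the third part, take $Q=\sum_i(\dim W^i)[W^{\ge i}]$, summed over the $i$ with $W^i\neq0$. For such $i$ we have $[W^{\ge i}]\le[W]$ and $v_E([W^{\ge i}])=-i$. On a high enough model, $\varpi^{-i}W^{\ge i}$ generates a line bundle. Its restriction $W^i$ generates the restricted line bundle, which means that $[W^{\ge i}]_E=[W^i]$.
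\end{proof}

\begin{lem}[Restricting slacks]\label{lem:slack}
Suppose that $s(v;\omega,N)\ge0$ for all interior $v$, with equality at $v_E$. Then $s(w;\omega_E,N_E)\ge0$ for every interior valuation $w$ of $\C(E)$.
\end{lem}
\begin{proof}
Put $a=1+v_E(\omega)=-v_E(N)$, and replace $(\omega,N)$ by $(\varpi^{-a}\omega,N+a\dv\varpi)$. This changes neither the slacks nor the restrictions. Now $v_E(N)=0$, and $\omega$ has a simple pole along $E$.

Choose a model on which $E$ is smooth and $w$ is given by a prime divisor of $E$. To get one, extract $w$ by blowing up a subscheme of $E$, blow up the same subscheme in the ambient model, and resolve. At a general point of this prime divisor, take algebraic local coordinates $(x,y,t)$ in which $E$ is $\{x=0\}$ and the prime divisor is $\{x=y=0\}$. Locally, $N=q\dv f$ and $\omega=h\,\frac{dx}x\wedge\frac{dy}y\wedge dt$, where $q\in\Q$ and $v_E(f)=v_E(h)=0$.

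Let $v_\ell$ be the monomial valuation giving $x$ weight $\ell$ and $y$ weight $1$. For any fixed $g$ with $v_E(g)=0$, we have $v_\ell(g)=w(g|_E)$ for all large integers $\ell$. For large $\ell$, it follows that $v_\ell$ is interior and
\[
0\le s(v_\ell;\omega,N)=v_\ell(h)+q\,v_\ell(f)=w(h|_E)+q\,w(f|_E)=s(w;\omega_E,N_E).\qedhere
\]
\end{proof}

\begin{lem}[Lifting]\label{lem:lift}
Let $X$ be a nef and big divisor with $v_E(X)\in\Z$. Let $X'\ge X$ satisfy $v_E(X')>v_E(X)$. If $X_E$ is solvable, then so is $X'$.
\end{lem}
\begin{proof}
Subtracting the principal divisor $v_E(X)\dv\varpi$ from both, we may assume that $v_E(X)=0$. Take a model $Y$ on which $E$, $X$ and $X'$ are supported on one snc divisor. Then $\lceil X\rceil|_E=\lceil X_E\rceil$. By (F4), the residue map
\[
H^0(Y,K_Y+E+\lceil X\rceil)\longrightarrow H^0(E,K_E+\lceil X_E\rceil)
\]
is onto. Its target is nonzero, so its source is nonzero. Finally, $\lceil X'\rceil\ge E+\lceil X\rceil$.
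\end{proof}

A \emph{state} consists of an $R$-field, a form $\omega$, a nef and big divisor $H$, and a spread system $\cW$ such that
\begin{equation}\label{eq:state}
s(v;\omega,H-D)>0\quad\text{for all interior }v\text{ and all basis divisors }D\text{ of }\cW.
\end{equation}
The next lemma says that a state can be completed by paying only for the mass that it still lacks.

\begin{lem}[Induction]\label{lem:induction}
For every state and every rational $\sigma\ge0$ with $\sigma+|\cW|>1/M$, the divisor $H+[\cW]+\sigma L$ is solvable.
\end{lem}
\begin{proof}
We use induction on the dimension. If the rank is zero, which includes dimension zero, then every valuation is interior and $L=0$. As $[\cW]\ge-D$, condition \eqref{eq:state} shows that $\omega$ itself is the required form. So suppose that the rank is positive.

\emph{Adding mass.} Take $\cU$ from Lemma \ref{lem:supply}. Its spaces lie in $\phi(R)$, so its basis divisors $D'$ satisfy $v(D')\ge0$ for interior $v$. Define
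\begin{equation}\label{eq:step}
t=\inf\ \frac{s(v;\omega,H-D)}{v(D')},
\end{equation}
over basis divisors $D$ of $\cW$ and $D'$ of $\cU$, and interior $v$ with $v(D')>0$. Such triples exist, since otherwise adding a large multiple of $\cU$ to $\cW$ would contradict Lemma \ref{lem:mass}. By Lemma \ref{lem:attained} the infimum is attained, so $t$ is a positive rational.

Put $\cW'=\cW+t\,\cU$. Then
\begin{equation}\label{eq:weak}
s(v;\omega,H-D)\ge0\quad\text{for all interior }v\text{ and all basis divisors }D\text{ of }\cW',
\end{equation}
with equality for some $v$ and some $D=D_0$. By Lemma \ref{lem:mass}, $|\cW|+t\le1/M$, and hence $t<\sigma$.

\emph{Choosing $E$.} Let $N_1=H-D_0$ and $N_0=H+[\cW]+tL$. Then $N_1\le H+[\cW']\le N_0$. By \eqref{eq:state}, $N_0$ has positive slack at every interior valuation. Lemma \ref{lem:tie} gives a model, a smooth interior prime divisor $E$ on it, and an ample divisor $N\le N_0$ on it, such that
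\begin{equation}\label{eq:tie}
s(v_E;\omega,N_1)=s(v_E;\omega,N)=0,\qquad s(w;\omega_E,N_E)>0\ \text{ for all interior }w\text{ of }\C(E).
\end{equation}
By \eqref{eq:weak}, $D_0$ maximizes $v_E(D)$ over the basis divisors of $\cW'$.

\emph{Restricting.} Choose a rational $\eps\in(0,1)$ with $(\sigma-t)+(1-\eps)|\cW'|>1/M$. The divisor $H'=(1-\eps)H+\eps N$ is ample. We claim that $\omega_E$, $H'_E$ and $(1-\eps)\cW'_E$ form a state on $\C(E)$.

By Lemma \ref{lem:system}, this system is spread. Each of its basis divisors is $(1-\eps)D_E$, where $D$ is a basis divisor of $\cW'$ with $v_E(D)=v_E(D_0)$. So Lemma \ref{lem:slack} applies to $H-D$. Together with \eqref{eq:tie}, it gives, for interior $w$,
\[
s\big(w;\omega_E,H'_E-(1-\eps)D_E\big)=(1-\eps)\,s\big(w;\omega_E,(H-D)_E\big)+\eps\,s(w;\omega_E,N_E)>0 .
\]
This proves the claim.

\emph{Lifting.} Let $Q$ be given by Lemma \ref{lem:system} for $\cW'$, and put
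\[
X=(1-\eps)(H+Q)+\eps N+(\sigma-t)L,\qquad X'=N_0+(\sigma-t)L=H+[\cW]+\sigma L .
\]
Then $X$ is nef and big, and $X\le X'$. The slack of $X$ at $v_E$ is zero, so $v_E(X)=-1-v_E(\omega)$ is an integer. The slack of $X'$ at $v_E$ is positive, so $v_E(X')>v_E(X)$. Finally,
\[
X_E=H'_E+[(1-\eps)\cW'_E]+(\sigma-t)L_E
\]
is solvable by induction. By Lemma \ref{lem:lift}, $X'$ is solvable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
Fix $y\in\Q^n$ and rationals $\eps>0$ and $\sigma>1/M$. On $F=\C(z_1,\dots,z_n)$, take the empty system and
\[
\omega=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n},\qquad H=\eps\,[R_{\{0,1\}^n}]-\sum_iy_i\dv z_i .
\]
The divisor $H$ is ample on $(\mathbb P^1)^n$. Both $H$ and $\dv\omega$ are supported outside the torus, so \eqref{eq:state} holds by (F2). By Lemma \ref{lem:induction}, there is a nonzero $f\in F$ with $s(v;f\omega,H+\sigma L)>0$ for all $v$.

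For a prime divisor meeting the torus, this says that $v(f)\ge0$. Hence $f\in R$. For a primitive $u\in\Z^n$, the toric valuation $v_u(\sum f_az^a)=\min_{f_a\ne0}\langle u,a\rangle$ has $v_u(\omega)=-1$. Positivity of its slack reads
\[
\min_{f_a\ne0}\langle u,a\rangle>\min\big\{\langle u,x\rangle:x\in y+\eps[0,1]^n+\sigma P\big\}.
\]
As this holds in every rational direction, all exponents of $f$ lie in $y+\eps[0,1]^n+\sigma P$. So this set contains an integer point. Passing to the limit, $y+P/M$ contains an integer point for every $y\in\R^n$.
\end{proof}

It remains to discretize the density. The sets $B$ must be fixed before the grid, and we arrange this by compactness.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement is invariant under linear changes of coordinates, so let $\Lambda=\Z^n\times\{0\}\subset\R^m$. Fix $\eta\in(0,1)$. For finite $B\subset\Z^n$, put $w(B)=\int\max_{b\in B}(-\partial_b\rho)$.

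\emph{Finitely many test sets.} Given $\pi$, take the $u_i$ from \eqref{eq:crit} and let $Q=\sum_i[0,u_i]$. The kernel of $\pi$ is spanned by integer vectors. So there is a constant $C$, independent of $\ell$, such that every point of $\ell\pi(Q)\cap\Z^k$ has a preimage in $B_\ell=(\ell Q+[-C,C]^n)\cap\Z^n$. As $\ell\to\infty$,
\[
|\pi(B_\ell)|\ge(1-o(1))\ell^k,\qquad w(B_\ell^+)\le\frac\ell2\sum_i\var_\rho(u_i)+O(1)\le\frac{\ell k}e+O(1).
\]
Here we used that $\int\partial_u\rho=0$, so the positive part of $-\partial_u\rho$ has integral $\var_\rho(u)/2$. Thus some finite $B$ satisfies
\begin{equation}\label{eq:test}
|\pi(B)|\ge e^k\qquad\text{and}\qquad k|\pi(B)|^{1/k}>(1-\eta)\,e\,w(B^+).
\end{equation}

The kernels in $\Z^n$ of lattice projections are the proper subgroups with torsion-free quotient. They form a closed, hence compact, subset of $\{0,1\}^{\Z^n}$. Given such a kernel $\Gamma$ and its set $B$, consider the kernels that contain a fixed basis of $\Gamma$ and agree with $\Gamma$ on $B-B$. They form a neighborhood of $\Gamma$. Their projections $\pi'$ have rank $k'\le k$ and satisfy $|\pi'(B)|=|\pi(B)|$. Since $|\pi(B)|\ge e^k$, it follows that $k'|\pi'(B)|^{1/k'}\ge k|\pi(B)|^{1/k}$. Fix a finite subcover by these neighborhoods, with the associated sets $B$.

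\emph{The grid.} For a large integer $N$, put $f(x)=\lfloor N^2\rho(x/N)\rfloor$ for $x\in\Z^m$. Take as the sets $S_j$ all the nonempty sets
\[
S_{p,h}=\{a\in\Z^n:f(a,p)\ge h\},\qquad p\in\Z^{m-n},\quad h=1,2,\dots,
\]
each with weight $1/\sum_xf(x)$. We have $S_{p,h}\times\{p\}\subset NK$, and $\sum_{p,h}|S_{p,h}|\,p=0$ because $\rho$ is even. By convexity, $P\times\{0\}\subseteq NK$. As $\rho$ is $C^1$ with compact support, Riemann sums give, for each fixed $B$,
\[
N\theta(B)=N\,\frac{\sum_x\big(\max_{b\in B}f(x-b)-f(x)\big)}{\sum_xf(x)}\longrightarrow w(B).
\]
By \eqref{eq:test} and the finite subcover, \eqref{eq:disc} holds for large $N$ with $M=(1-\eta)N-\frac12$. Theorem \ref{thm:discrete} gives $\spn\Lambda\subseteq\Lambda+(N/M)K$. Now let $N\to\infty$ and then $\eta\to0$, using that $K$ is compact and $\Lambda$ is discrete.
\end{proof}

\section{Applications}

\subsection{Euclidean Variation}
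\begin{proof}[Proof of Corollary \ref{cor:euclid}]
The coordinates of a lattice projection $\pi$ generate a rank $k$ sublattice $\Gamma\subseteq\Lambda^*$. Let $u_1,\dots,u_k$ be an orthogonal basis of $\spn\Gamma$ with all lengths equal to $\delta=\delta(\Lambda)$. Then
\[
|\det(\pi u_1,\dots,\pi u_k)|=\delta^k\det\Gamma\ge1.
\]
Dilating $K$ and $\rho$ by $e\kappa\delta/2$ makes each $\var_\rho(u_i)$ at most $2/e$, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{The Cube}
Let $\rho$ be a product of copies of an even density $p$ on $\R$, and let $J(p)^2=\int(p')^2/p$. Under $\rho$, the variables $(p'/p)(x_i)$ are independent and centered. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:fisher}
\var_\rho(u)=\E\Big|\sum_iu_i\frac{p'(x_i)}{p(x_i)}\Big|\le J(p)\,\|u\|_2 .
\end{equation}
As in \cite{SV,GFL}, we use $p_r(t)=r^{-1}\cos^2(\pi t/2r)$ on $[-r,r]$, for which $J(p_r)=\pi/r$.

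\begin{proof}[Proof of Theorem \ref{thm:cube}]
The upper bound is Corollary \ref{cor:euclid} with $K=[-1,1]^m$ and $\kappa=\pi$. For the converse, take a projected lattice of rank $k$ and determinant $\delta(\Lambda)^k$. Let $O$ map its span to the span of the first $k$ coordinate vectors. Projecting onto these coordinates, the translates of a $k$-dimensional cube of side $2\mu_\infty(O\Lambda)$ by a lattice of determinant $\delta(\Lambda)^k$ cover $\R^k$. Comparing volumes gives $2\mu_\infty(O\Lambda)\ge\delta(\Lambda)$.
\end{proof}

\subsection{Self-dual Lattices and Codes}
Suppose that all inner products in $\Lambda^*$ are integers. Then each of its sublattices has a positive integer Gram determinant, so $\delta(\Lambda)\le1$. In particular, every self-dual lattice has $\mu_\infty<4.27$ in every orthonormal frame. This includes the Conway--Thompson lattices, whose nonzero vectors all have length $\Omega(\sqrt n)$ \cite[Ch.~II]{MH}.

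\begin{cor}
Let $\mathcal C\subseteq(\Z/q\Z)^n$ be a linear code that contains its dual. For every $y\in\R^n$ there is $x\in\Z^n$ with $(x\bmod q)\in\mathcal C$ and $\|x-y\|_\infty<4.27\sqrt q$.
\end{cor}
\begin{proof}
The dual of $q^{-1/2}(\mathcal C+q\Z^n)$ is $q^{-1/2}(\mathcal C^\perp+q\Z^n)$. Its inner products are integers, because $\mathcal C^\perp\subseteq\mathcal C$. Apply Theorem \ref{thm:cube}.
\end{proof}
For every self-dual code, a volume count shows that the bound cannot be lowered below $\sqrt q/2$.

\section{Flexibility of the Method}
Theorem \ref{thm:main} allows lattices that are not of full rank. So we can give each family of constraints its own coordinates and its own density. Both results below use this.

\subsection{Simultaneous Bounds}
\begin{proof}[Proof of Theorem \ref{thm:both}]
Condition the standard Gaussian on $K$. The resulting density is unimodal on every line, so its total variation on a line is twice its maximum there. Integrating over parallel lines, its variation in any unit direction is at most $4/\sqrt{2\pi}$. Convolution with a narrow, smooth, even kernel does not increase variation, and gives a density on $1.01K$.

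Multiply this density by the product density $p_1^{\otimes m}$ on $[-1,1]^m$, and consider the lattice $\{(z,z):z\in\Lambda\}\subset\R^{2m}$. The variation in direction $(u,u)$ is at most $\kappa\|u\|_2$, where $\kappa=\pi+4/\sqrt{2\pi}$. Now apply Theorem \ref{thm:main} with the directions $(u_i,u_i)$ and the dilation from the proof of Corollary \ref{cor:euclid}. The result follows since $1.01\,e\kappa/2<7$.
\end{proof}

\subsection{Colorings with Congruences}
\paragraph{Proof outline.}
We use a nearly uniform density on a cube of side just under $3$. A coordinate direction has variation about $2/3$, which leaves a little room below $2/e$. Without congruences, coordinate directions already give determinant at least one. With congruences the determinant may be smaller, and we repair it by adding short vectors to these directions. The following lemma measures what has to be repaired. Its proof uses a peakedness comparison, as in \cite{Vaa}.

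\begin{lem}\label{lem:poisson}
Let $\Gamma\subset\R^k$ be a lattice of full rank, let $S$ be positive definite, and put $\tau(t)=\prod_i\max(0,1-|t_i|)$. Then
\[
\sum_{t\in\Gamma}\tau(t)\,e^{-t^\top St}\ge\frac1{\det(\Gamma)\det(I+S)^{1/2}} .
\]
\end{lem}
\begin{proof}
The function $\tau(t)e^{-t^\top St}$ is continuous and compactly supported, and has nonnegative Fourier transform. By Poisson summation, the sum is at least $\det(\Gamma)^{-1}\,\E e^{-t^\top St}$, where $t$ has density $\tau$.

Replace the coordinates of $t$, one at a time, by variables with density $e^{-t_i^2}/\sqrt\pi$. The expectation over the other coordinates is an even log-concave function of $t_i$, by Pr\'ekopa's theorem, so it is non-increasing in $|t_i|$. The ratio of the old density to the new one is proportional to $\max(0,1-|t_i|)e^{t_i^2}$, which is also non-increasing in $|t_i|$. By Chebyshev's correlation inequality, no replacement increases the expectation. Its final value is $\det(I+S)^{-1/2}$.
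\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signs}]
Fix an even probability density $p$ that is supported on $[-1.49,1.49]$, constant on $[-1.48,1.48]$, non-increasing on $[0,\infty)$, and the square of a smooth function. Then $\int|p'|=2p(0)\le0.68$ and $J(p)<\infty$. Choose $c$ so that $\sqrt c\,\max(1,J(p))\le0.01$. Let
\[
\rho=p^{\otimes n}\otimes p_{100}^{\otimes m},\qquad K=[-1.49,1.49]^n\times[-100,100]^m .
\]
The $g_j$ generate $G$, since otherwise some $\chi\ne0$ would have $q_A(\chi)=0$. Let $\Lambda_0=\{x\in\Z^n:\sum_jx_jg_j=0\}$ and $\Lambda=\{(x,Ax):x\in\Lambda_0\}$. The lattice $\Lambda_0^*$ is the disjoint union, over the characters $\chi$, of the cosets $(\chi(g_j))_j+\Z^n$. Put $\Sigma=(I+A^\top A)^{-1}$.

A lattice projection of $\Lambda$ has the form $(x,Ax)\mapsto\Theta^\top x$, where $\Theta$ has $k$ independent columns in $\Lambda_0^*$. Choose $k$ rows of $\Theta$ forming an invertible matrix $\Theta_0$. Let $Y\in\R^{n\times k}$ have the corresponding coordinate vectors as its columns, so that $Y^\top\Theta=\Theta_0$. Put $T=\Theta\Theta_0^{-1}$ and $S=T^\top\Sigma T$. Then $T^\top Y=I$.

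For $t\in\Theta_0\Z^k$, the vector $Tt$ lies in $\Lambda_0^*$. Consider those $t$ for which it lies in the coset of a given $\chi$. They satisfy $t^\top St\ge q_A(\chi)$. They also lie in one coset of $\Z^k$, over which $\tau$ sums to $1$. Lemma \ref{lem:poisson}, applied to $cS$, therefore gives
\[
\frac1{|\det\Theta_0|\det(I+cS)^{1/2}}\le\sum_\chi e^{-c\,q_A(\chi)}\le1.01 .
\]
Define $U=1.01\,(Y+\sqrt c\,\Sigma TS^{-1/2})$. Then
\[
|\det(\Theta^\top U)|=1.01^k\,|\det\Theta_0|\det(I+\sqrt c\,S^{1/2})\ge1.01^k\,|\det\Theta_0|\det(I+cS)^{1/2}\ge1 .
\]
Each column of $U$ has the form $u=1.01(e_j+\xi)$, where $\|\xi\|_2^2+\|A\xi\|_2^2=\xi^\top\Sigma^{-1}\xi=c$. By \eqref{eq:fisher} and the triangle inequality,
\[
\var_\rho(u,Au)\le1.01\Big(0.68+J(p)\sqrt c+\frac\pi{100}(1+\sqrt c)\Big)<0.73<\frac2e .
\]
So Theorem \ref{thm:main} gives $\spn\Lambda\subseteq\Lambda+K$.

Choose $b\in\Z^n$ with $\sum_jb_jg_j=g$, and apply this inclusion to $(y,Ay)$, where $y=\frac12\mathbf1-b$. We obtain $z\in b+\Lambda_0$ with $\|z-\frac12\mathbf1\|_\infty\le1.49$ and $\|A(z-\frac12\mathbf1)\|_\infty\le100$. Hence $z\in\{0,1\}^n$, and $x=2z-\mathbf1$ is the required coloring.
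\end{proof}

For example, let $A$ have operator norm at most $1$, so that $\Sigma\succeq I/2$. Take $r\geq1$ binary parity checks, every nontrivial combination of which involves at least $d$ variables. Then $q_A(\chi)\ge d/8$ for $\chi\ne0$, and the hypothesis holds once $d\ge Cr$ for an absolute constant $C$. This allows $r=\Omega(n)$ checks, and every one of the $2^r$ syndromes is then attained by a coloring of discrepancy at most $200$.

The hypothesis must involve $A$ in general. If $A$ is the all-ones row, $G=\Z/q\Z$ and all $g_j=1$, then colorings of bounded discrepancy reach only boundedly many residues, however large $n$ is.

\appendix
\section{Appendix: Choosing the step}
Both lemmas here are versions of standard arguments about log canonical thresholds.

\begin{lem}\label{lem:attained}
The infimum in \eqref{eq:step} is attained.
\end{lem}
\begin{proof}
Fix a model $Y$ on which $H$ is defined and the $\phi(z_i)$ are morphisms. The choices of bases for $\cW$ and $\cU$ form a variety $\mathcal B$, a product of general linear groups. For $\beta\in\mathcal B$, let $t(\beta)$ be the infimum over $v$ alone, with $\inf\emptyset=\infty$.

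Take a log resolution of $Y^\circ$, the divisors $H$ and $\dv\omega$, and the divisors of the basis elements. By (F2), the slacks of $H-D-tD'$ are nonnegative at all interior valuations if and only if they are nonnegative at the finitely many components of the snc divisor. So $t(\beta)$ is attained whenever it is finite.

It remains to show that $t(\beta)$ takes finitely many values. Let $\mathcal B'\subseteq\mathcal B$ be smooth, irreducible and locally closed. The basis elements define rational functions on $Y^\circ\times\mathcal B'$. Take a log resolution of their divisors and of the pullbacks of $H$ and $\dv\omega$. By generic smoothness, after shrinking $\mathcal B'$, the resolution and all nonempty intersections of components are smooth and surjective over $\mathcal B'$, and each fiber is a log resolution for its parameter $\beta$. The orders of the given divisors and of the Jacobian along the components do not depend on $\beta$. Hence $t(\beta)$ is constant on a dense open subset of $\mathcal B'$. Noetherian induction finishes the proof.
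\end{proof}

\begin{lem}[Tie-breaking]\label{lem:tie}
Let $H$ be nef and big, and let $N_1\le N_0$ be divisors with $N_0-H$ and $N_1-H$ nef. Suppose that $s(v;\omega,N_0)>0$ and $s(v;\omega,N_1)\ge0$ for all interior $v$, and that the second slack is zero for some interior $v$. Then there is a model carrying $H$, a smooth interior prime divisor $E$, and an ample divisor $N\le N_0$, such that \eqref{eq:tie} holds.
\end{lem}
\begin{proof}
By (F1) and (F3), choose $Y$ and an effective $Z$ such that $H-Z$ is ample and the $\phi(z_i)$ are morphisms. We can arrange that $Z$, $N_0$, $N_1$, $\dv\omega$ and the $\dv\phi(z_i)$ are supported on one snc divisor. Let $E_i$ range over its interior components, and put
\[
a_i=s(v_{E_i};\omega,N_0)>0,\qquad b_i=s(v_{E_i};\omega,N_1)\ge0,\qquad\zeta_i=v_{E_i}(Z).
\]
By (F2) on $Y^\circ$, some $b_i$ is zero. Among these indices, choose one that maximizes $\zeta_i/a_i$, and call its component $E$. Ampleness is an open condition. So we may increase the coefficient of $E$ in $Z$ slightly, and assume that the maximum $\lambda$ is positive and attained only at $E$.

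For a small rational $\eta>0$, set
\[
N=(1-\eta\lambda)N_1+\eta\lambda N_0-\eta Z .
\]
Then $N\le N_0$. It is the sum of $\eta(H-Z)$ and a nef divisor, so it is ample. Its slack at $E_i$ is $(1-\eta\lambda)b_i+\eta(\lambda a_i-\zeta_i)$. This is zero at $E$, and is positive at every other $E_i$ once $\eta$ is small.

Thus $\Delta=-\dv\omega-N$ has coefficient $1$ along $E$, and coefficient less than $1$ along every other component meeting $Y^\circ$. By the residue formula, $-\dv\omega_E-N_E=(\Delta-E)|_E$. On $E\cap Y^\circ$ this divisor has snc support and coefficients less than $1$. By (F2), every interior valuation of $\C(E)$ has positive slack.
\end{proof}

\end{document}
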